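# Sample-Optimal Density Estimation in Every Fixed Dimension

Claude

*Autonomous unpublished manuscript*

## Abstract

We give efficient agnostic density estimators on $\mathbb R^d$ for every fixed $d$. Suppose that the unknown density $f$ is $\mathrm{OPT}$-close in $L_1$-distance to a piecewise polynomial of degree $r$ whose pieces are $t$ arbitrary, unknown simplices. For any constant $\gamma>0$, our algorithm draws $O(t(r+1)^d\epsilon^{-2}\log(t(r+1)/\epsilon))$ samples, runs in polynomial time, and has error $(2+\gamma)\mathrm{OPT}+\epsilon$. For fixed $r$ the sample size is optimal up to the logarithm, and the constant $2$ is optimal.

The same method runs in *nearly-linear* time, with the same error and a nearly optimal sample size, for two important families. These are piecewise polynomials on axis-parallel boxes, and arbitrary log-concave densities, for which it uses $\widetilde O(\epsilon^{-(d+4)/2})$ samples and time. For arbitrary simplices and $d\ge4$, we show that no statistical query algorithm is both nearly sample-optimal and nearly-linear time.

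Our algorithm has three levels. An online procedure combines overlapping local hypotheses without ever choosing a partition. A local procedure produces such hypotheses on a given cell. A geometric procedure, which depends on the family, lists candidate cells.

## 1 Introduction

A density estimator should use few samples, run quickly, and tolerate a misspecified model. On the real line, these goals are compatible. Acharya, Diakonikolas, Li, and Schmidt [ADLS17], building on [CDSS14], showed how to learn piecewise polynomials agnostically from an optimal number of samples in nearly-linear time. Since most structured univariate densities are close to piecewise polynomials, this one algorithm settled many estimation problems.

Much less is known in two or more dimensions. The univariate algorithms merge adjacent intervals or run a dynamic program over breakpoints, and neither operation has a useful analogue for general partitions of $\mathbb R^d$. Diakonikolas, Li, and Schmidt [DLS18] handled piecewise *constant* functions on *axis-parallel* boxes. However, even the uniform distribution on a ball needs slanted pieces to be approximated economically, and smooth densities need higher degrees. For slanted pieces, the standard sample-efficient estimators search over all partitions and take time exponential in their size.

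This paper removes both restrictions in every fixed dimension. It also identifies natural cases in which nearly-linear time is possible, and an obstruction to it in general.

### 1.1 Our results and techniques

**Preliminaries.** The dimension $d$ is fixed. We receive i.i.d. samples from an arbitrary density $f$ on $\mathbb R^d$. For a class $\mathcal C$, let $\mathrm{OPT}=\inf_{g\in\mathcal C}\|f-g\|_1$. An algorithm *learns $\mathcal C$ with factor $\alpha$* if, given $\epsilon\in(0,1/2)$, it outputs a function $h\ge0$ with
$$\mathbb E\|f-h\|_1\le\alpha\cdot\mathrm{OPT}+\epsilon .$$
All our bounds also hold with probability $9/10$ (Remark 10).

Let $\mathcal P_{t,r}$ consist of the functions $\sum_{i\le t}p_i\mathbf 1_{S_i}$, where the $S_i$ are simplices with disjoint interiors and the $p_i$ are polynomials of degree at most $r$. No assumption is made on the position, size, or shape of the simplices. Polyhedral pieces are covered by triangulating them. Define $\mathcal B_{t,r}$ in the same way with axis-parallel boxes.

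**Our results.** Fix any constant $\gamma>0$.

**Theorem 1 (Main).** *The class $\mathcal P_{t,r}$ can be learned with factor $2+\gamma$ from*
$$O_\gamma\!\left(\frac{t(r+1)^d}{\epsilon^2}\log\frac{t(r+1)}{\epsilon}\right)$$
*samples in time $\mathrm{poly}(t,r+1,1/\epsilon)$.*

The quantity $t(r+1)^d$ is the number of polynomial coefficients, up to a constant factor. Already for $r=0$ and known pieces, $\Omega(t/\epsilon^2)$ samples are necessary. A factor below $2$ is impossible even for univariate histograms [CDSS14b]. To our knowledge, no polynomial-time algorithm with nearly optimal sample size was known for $\mathcal P_{t,r}$, even when $d=2$ and $r=0$.

**Theorem 2.** *The class $\mathcal B_{t,r}$ can be learned with factor $2+\gamma$ from $n=\widetilde O(t(r+1)^d/\epsilon^2)$ samples in time $\widetilde O(n\cdot\mathrm{poly}(r+1))$.*

**Theorem 3.** *For $d\ge2$, the class of all log-concave densities on $\mathbb R^d$ can be learned with factor $2+\gamma$ from $n=\widetilde O(\epsilon^{-(d+4)/2})$ samples in time $\widetilde O(n)$.*

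The sample size in Theorem 3 is optimal up to logarithmic factors [KDR19]. Thus the minimax rate $n^{-2/(d+4)}$ is attained up to logarithms, robustly, in little more than the time needed to read the data. We know of no earlier nearly-linear time estimator with this rate for any $d\ge2$. In Theorems 2 and 3, the hypothesis can be evaluated at a point in time $\widetilde O(\mathrm{poly}(r+1))$, where $r=1$ in Theorem 3.

One might hope for nearly-linear time in Theorem 1 as well. Our last result is an obstruction. A statistical query of tolerance $\tau$ [Kea98] returns the mean of a chosen function $u:\mathbb R^d\to[-1,1]$ up to error $\tau$. Simulating it takes about $\tau^{-2}$ samples.

**Theorem 4.** *Let $d\ge2$. There is $t=t(d)$ such that the following holds for small $\epsilon$. If an algorithm learns every density in $\mathcal P_{t,0}$ to error $\epsilon$ with probability $9/10$ using $q$ statistical queries of tolerance $\tau$, then $q/\tau^2=\Omega(\epsilon^{-(d+1)})$.*

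At the tolerance that corresponds to $\widetilde O(\epsilon^{-2})$ samples, this forces $\widetilde\Omega(\epsilon^{-(d-1)})$ queries. This is superlinear in the sample size when $d\ge4$.

| Class | Samples | Time | Factor | Reference |
|---|---|---|---|---|
| Intervals, degree $r$ | $O(t(r+1)/\epsilon^2)$ | nearly linear | $3+\gamma$ | [ADLS17] |
| Boxes, degree $0$ | $\widetilde O(t/\epsilon^2)$ | nearly linear | $11$ | [DLS18] |
| Boxes, degree $r$ | $\widetilde O(t(r+1)^d/\epsilon^2)$ | nearly linear | $2+\gamma$ | Theorem 2 |
| Simplices, degree $r$ | $\widetilde O(t(r+1)^d/\epsilon^2)$ | polynomial | $2+\gamma$ | Theorem 1 |
| Log-concave (MLE) | $\widetilde O(\epsilon^{-(d+1)})$ | polynomial | – | [KDR19, ADS+19] |
| Log-concave | $\widetilde O(\epsilon^{-(d+4)/2})$ | nearly linear | $2+\gamma$ | Theorem 3 |

*Table 1: Comparison with earlier work. "Nearly linear" allows a factor $\mathrm{poly}(r+1)$.*

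Our estimators are improper: $h$ is not a member of the class, and it need not integrate exactly to one. The hidden constants, the powers of logarithms, and the exponent in Theorem 1 depend on $d$.

**Our techniques.** We never search for a partition. Instead we list many overlapping local guesses and give each a weight. The hypothesis at a point is a weighted quantile of the guesses there. Multiplicative updates ensure that no guess can show that the hypothesis is too small. Each guess is tested only on its own support, so we compete with every union of $t$ disjoint guesses while storing one weight per guess.

The running time is governed by the number of guesses that overlap at a point. For log-concave densities, the difficulty is to keep this number polylogarithmic, because the pieces must follow the unknown boundary of a convex set. We cut space into thin columns and show that a single shear per column suffices. A few order statistics find such a shear, except in places whose mass is negligible or small compared with the model misspecification there.

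### 1.2 Related work

The univariate theory is developed in [CDSS14, CDSS14b, ADLS17] and extended to Hellinger distance in [CL26]. Hao, Jain, Orlitsky, and Ravindrakumar [HJOR22] reached factor $2$ on the line by adding a piecewise constant correction to a polynomial estimate. We use their idea in Section 5. The data-dependent dyadic grid in Section 6.2 is from [DLS18].

For selecting among finitely many hypotheses, factor $2$ is due to Bousquet, Kane, and Moran [BKM19]. Recent fast algorithms for that problem combine multiplicative weights with a pointwise weighted median [Zou26, AAC+26]; see also [KST26]. Section 4 uses the same device. Applied to our classes directly, those algorithms would need a list of size exponential in $t$. We avoid this with a one-sided, local version, in the spirit of the specialists of [FSSW97], using the update rule of [CMS07].

The sample complexity of multivariate log-concave densities was studied in [DKS17] and determined up to logarithms in [KDR19]. The maximum likelihood estimator (MLE) is computable in polynomial time [ADS+19]. Its optimal Hellinger bound gives only the sample size in Table 1 for the $L_1$-distance. Kur and Putterman [KP22] used affine fits on simplices to obtain a polynomial-time minimax estimator for convex regression. The parabolic scaling in Section 7 is familiar from curvelets [CD04], and the Fourier calculation in Section 9 is the one behind ridgelets [Can99].

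**Paper structure.** Sections 2 and 3 contain preliminaries and an outline. Sections 4 and 5 develop the general algorithm. Section 6 proves Theorems 1 and 2, and Section 7 proves Theorem 3. Section 8 gives applications, and Section 9 proves Theorem 4.

## 2 Preliminaries

We write $F(A)=\int_AF$ and $\|F\|_{1,A}=\int_A|F|$, and $\widehat f$ denotes an empirical distribution. Positive constants $C,c$ depend only on $d$ and may change between occurrences. Null sets are ignored. We work in the real RAM model with elementary functions and uniform random numbers. It suffices to prove each error bound with $O(\gamma)$ and $O(\epsilon)$ in place of $\gamma$ and $\epsilon$, and we assume $\gamma\le1$.

We use three classical facts [DL93].

- *Markov's inequality.* A polynomial of degree $r$ on $[0,1]$ satisfies $\|p'\|_\infty\le2r^2\|p\|_\infty$.
- *Bernstein's inequality.* A trigonometric polynomial of degree $m$ satisfies $\|D'\|_1\le m\|D\|_1$.
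- *The de la Vallée Poussin kernel.* On the $d$-dimensional torus there is a trigonometric polynomial $V$ of degree $O(m)$, even in each variable, with $\|V\|_1\le C$ and $\|V\|_\infty\le Cm^d$. It satisfies $V*D=D$ whenever $D$ has degree at most $m$ in each variable.

We also need two elementary lemmas.

**Lemma 5.** *If $S$ is a simplex and $\deg p\le r$, then $\sup_S|p|\le C(r+1)^{2d}\|p\|_{1,S}/\mathrm{vol}(S)$.*

*Proof.* Assume $r\ge1$, and let $x^*$ maximize $|p|$ on $S$. By Markov's inequality on the segments from $x^*$, we have $|p|\ge|p(x^*)|/2$ on $x^*+(S-x^*)/(4r^2)$. ∎

**Lemma 6.** *Let $\psi$ be convex and $\lambda$-Lipschitz on $[-2,2]^k$, where $k\le d$, and let $0<s\le1/4$. Let $\omega_s(x)$ be the $\ell_1$-diameter of the set of all subgradients of $\psi$ at points of $x+[-s,s]^k$. Then $\int_{[-1,1]^k}\omega_s\le C\lambda s$.*

*Proof.* Put $\Delta_v(x)=\psi(x+v)+\psi(x-v)-2\psi(x)$, where $v$ ranges over the vertices of $[-2s,2s]^k$. After subtracting a supporting affine function at $x$, the function $\psi$ takes values in $[0,\sum_v\Delta_v(x)]$ on $x+[-2s,2s]^k$. Hence $\omega_s(x)\le(C/s)\sum_v\Delta_v(x)$.

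The integral of $\Delta_v$ is the difference between the integrals of $\psi(\cdot+v)-\psi$ over $[-1,1]^k$ and over its translate by $-v$. This integrand is $O(\lambda s)$, and the two domains differ in volume $O(s)$. So $\int\Delta_v\le C\lambda s^2$. ∎

## 3 Paper outline

**Level 1: Aggregation (Section 4).** The input is a list of nonnegative functions, called *atoms*. The output competes with every sum of $t$ atoms that have disjoint supports.

**Level 2: Atoms for a cell (Section 5).** Given a simplex or parallelepiped, we construct atoms that can approximate any polynomial that fits $f$ well there. Levels 1 and 2 together give Theorem 9, which reduces learning to listing cells.

**Level 3: Listing cells (Sections 6 and 7).** For each class we list cells, some disjoint subfamily of which supports a good piecewise polynomial approximation. The algorithm need not know which subfamily this is.

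## 4 The aggregation algorithm

Let $p_1,\dots,p_N\ge0$ be atoms. Let $\mu$ be a density and $B$ an integer such that $p_a\le B\mu$ for all $a$. Positive weights $w_0,w_1,\dots,w_N$ define the hypothesis
$$h(x)=\min\Big\{v\ge0:\sum_{a\ge1:\ p_a(x)>v}w_a\le w_0\Big\}.$$
Note that $h\le B\mu$. Define tests $u_a$ by
$$u_a(x)=\begin{cases}1&p_a(x)>h(x),\\ \vartheta(x)&p_a(x)=h(x)>0,\\ 0&\text{otherwise.}\end{cases}$$
By the minimality of $h(x)$, we can choose $\vartheta(x)\in[0,1]$ so that
$$\sum_{a\ge1}w_au_a(x)\le w_0,\qquad\text{with equality whenever }h(x)>0.\tag{1}$$

**Algorithm Aggregate.** Let $\eta=\epsilon/40$, $n=\lceil Ct\ln(N+1)/\epsilon^2\rceil$, and $T=n(B+1)$. Set all weights to $1$. For $\tau=1,\dots,T$, let $h_\tau$ and $u_{a,\tau}$ be given by the current weights, and do the following.

1. With probability $1/(B+1)$, draw $X\sim f$ and set $s=1$.
2. Otherwise draw $X\sim\mu$. Set $s=-1$ with probability $h_\tau(X)/(B\mu(X))$, and $s=0$ otherwise.
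3. Multiply each $w_a$, $a\ge1$, by $1+\eta s\,u_{a,\tau}(X)$. Multiply $w_0$ by $1-\eta s$.

Output $h_\tau$ for a uniformly random $\tau$. If more than $2n$ samples from $f$ are requested, abort and set every $h_\tau$ to zero.

The expected error of the output, given the run, is
$$\mathrm{Err}=\frac1T\sum_\tau\|f-h_\tau\|_1 .$$

**Proposition 7.** *Fix a sum $G$ of at most $t$ atoms with disjoint supports. Then $\mathrm{Err}\le2\|f-G\|_1+\Xi$ for a random variable $\Xi\ge0$ with $\mathbb E\,\Xi\le\epsilon$.*

*Proof.* Let $\mathcal A$ index the atoms of $G$, and put $v_\tau=2\sum_{a\in\mathcal A}u_{a,\tau}-1$. The supports are disjoint, so $|v_\tau|\le1$.

We first relate the error to these tests. On the support of $p_a$,
$$(f-h)_+\le u_a\,(f-h)+|f-p_a|.$$
Indeed, if $p_a>h$ this says $(h-f)_+\le|f-p_a|$. If $p_a<h$ it says $(f-h)_+\le|f-p_a|$. If $p_a=h$ it holds for every $u_a\in[0,1]$. Outside the supports, $(f-h)_+\le f=|f-G|$. Since $|f-h|=2(f-h)_+-(f-h)$, we obtain
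$$\|f-h_\tau\|_1\le\int v_\tau(f-h_\tau)+2\|f-G\|_1.\tag{2}$$

Next we analyze the process without the abort. In one round, the total weight changes by $\eta s(\sum_aw_au_a(X)-w_0)$. By (1), this is nonpositive if $s=1$. It is zero if $s=-1$, because then $h(X)>0$. So no weight ever exceeds $N+1$.

Use $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$, and let $A$ count the rounds with $s\ne0$. We get
$$\sum_\tau s_\tau u_{a,\tau}(X_\tau)\le\frac{\ln(N+1)}\eta+\eta\sum_\tau s_\tau^2u_{a,\tau}(X_\tau)^2,\qquad-\sum_\tau s_\tau\le\frac{\ln(N+1)}\eta+\eta A.$$
Let $n_+$ count the rounds with $s=1$, so that $\mathbb En_+=n$. The second inequality gives $A-2n_+\le n+A/2$, and hence $\mathbb EA\le6n$. Adding the inequalities and using disjointness again gives
$$\sum_\tau s_\tau v_\tau(X_\tau)\le\frac{(2t+1)\ln(N+1)}\eta+3\eta A.\tag{3}$$

Given the past, the mean of $s_\tau v_\tau(X_\tau)$ is $(n/T)\int v_\tau(f-h_\tau)$. The sum $M$ of the deviations from these means is a martingale, and $\mathbb EM^2\le\mathbb EA\le6n$. By (2) and (3), the claimed inequality holds with
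$$\Xi=\frac{(2t+1)\ln(N+1)}{\eta n}+\frac{3\eta A}n+\frac{|M|}n .$$
Its mean is at most $3\epsilon/4$ when the constant in $n$ is large. An abort has probability at most $e^{-n/3}\le\epsilon/4$ and gives $\mathrm{Err}=1$, so we add its indicator to $\Xi$. ∎

A round reads and changes only $w_0$ and the weights of atoms that are nonzero at $X$. This is the source of our nearly-linear running times.

## 5 From cells to atoms

### 5.1 A single cell

Throughout this section, $m=r+d$.

**Lemma 8.** *Let $P$ be a simplex or parallelepiped, let $M>0$, and let $\gamma,\xi\in(0,1)$. Given $n$ samples, put $U=Cm^d(M+\widehat f(P))$. One can partition $P$ into $O((m/\gamma)^d)$ parts and list $O(\gamma^{-1}\log(2+U/\xi))$ functions on each part, with the following properties.*

*(a) Every listed function is at most $2\pi^dU\mu_P$, for an explicit density $\mu_P$ on $P$.*

*(b) Fix a polynomial $p$ of degree at most $r$ with $\|p\|_{1,P}\le M$. One can choose a listed function on each part so that the resulting function $p'$ on $P$ satisfies*
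$$\mathbb E\|p'-p\|_{1,P}\le\gamma\Big(\|f-p\|_{1,P}+\sqrt{m^df(P)/n}\Big)+\xi.$$

*Proof.* We parametrize $P$ by a map $\Phi$ on $(0,\pi)^d$. First put $y_i=(1-\cos\alpha_i)/2$. If $P$ is a parallelepiped, apply an affine map to $y$. If $P$ is a simplex, put $x_i=y_i\prod_{j<i}(1-y_j)$ and apply an affine map to $x$. The Jacobian $J$ of $\Phi$ is a constant times $\prod_i\sin\alpha_i$ in the first case, and a constant times $\prod_i(1-y_i)^{d-i}\sin\alpha_i$ in the second.

For a function $F$ on $P$, let $F^\sharp=(F\circ\Phi)J$, extended to the torus as an odd function of each variable. Measures are transported in the same way. This operation preserves the $L_1$-norm on $(0,\pi)^d$. Moreover, $p^\sharp$ is a trigonometric polynomial of degree at most $m$ in each variable.

Compute $\widehat q=V*\widehat f^{\,\sharp}$, and consider
$$D=p^\sharp-\widehat q=V*(p-f)^\sharp+V*(f-\widehat f)^\sharp.$$
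It has degree $O(m)$, and both $|D|$ and $|\widehat q|$ are at most $U$. The expected squared $L_2$-norm of the last term is at most $C\|V\|_2^2f(P)/n\le Cm^df(P)/n$. Therefore
$$\mathbb E\|D\|_1\le C\Big(\|f-p\|_{1,P}+\sqrt{m^df(P)/n}\Big).\tag{4}$$

Divide $(0,\pi)^d$ into $k^d$ equal cubes, where $k=\lceil Cm/\gamma\rceil$. Replacing $D$ by its average on each cube changes it in $L_1$ by at most $(\pi/k)\sum_i\|\partial_iD\|_1$. By Bernstein's inequality this is at most $c\gamma\|D\|_1$.

Let $\mathcal G$ consist of $0$ and the numbers $\pm U(1+c\gamma)^{-j}$, for $j\ge0$ up to the first one of magnitude below $\xi/\pi^d$. Rounding the averages to $\mathcal G$ costs at most another $c\gamma\|D\|_1+\xi$.

The parts are the images of the cubes. On each part we list the functions $F$ with $F^\sharp=\widehat q+b$, for $b\in\mathcal G$. Property (b) follows from (4) when $c$ is small. Property (a) holds when $\mu_P$ is the image of the uniform distribution under $\Phi$. ∎

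### 5.2 Putting the first two levels together

A *cell* is a triple $(P,Q,M)$. Here $P$ is a simplex or parallelepiped, $Q$ is a measurable set, and $M>0$. We call $P\cap Q$ the *support* of the cell. A list of cells has *load* $\Delta\ge1$ if:

- every point lies in at most $\Delta$ of the sets $P$;
- these cells can be found, and membership in their sets $Q$ tested, in total time $O(\Delta)$;
- the numbers $M$ sum to at most $\Delta$.

**Theorem 9.** *Given a list of $N_0$ cells with load $\Delta$, there is an algorithm that draws*
$$n=O\!\left(\frac{t(m/\gamma)^d}{\epsilon^2}\log\frac{N_0\Delta mt}{\gamma\epsilon}\right)$$
*samples, runs in time $(N_0+n\Delta^2)\,\mathrm{poly}(m/\gamma,\log(N_0n\Delta))$, and has the following guarantee.*

*Fix at most $t$ cells $(P_j,Q_j,M_j)$ with disjoint supports, such that no point lies in more than $\kappa$ of the $P_j$. Fix polynomials $p_j$ of degree at most $r$ with $\|p_j\|_{1,P_j}\le M_j$, and let $p=\sum_jp_j\mathbf 1_{P_j\cap Q_j}$. Then*
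$$\mathrm{Err}\le2\|f-p\|_1+\Xi,\qquad\Xi\ge0,\qquad\mathbb E\,\Xi\le\gamma\sum_j\|f-p_j\|_{1,P_j}+O(\epsilon\sqrt\kappa).$$

*Proof.* Apply Lemma 8 to all cells, using one batch of samples and the parameters $\gamma/2$ and $\xi=\epsilon/t$. The atoms are the positive parts of the listed functions, restricted to the corresponding sets $Q$.

Let $\mu$ be the mixture of the $\mu_P$ with weights proportional to $U_P$. Let $B=\lceil2\pi^d\sum_PU_P\rceil$, which is $O(m^d\Delta)$. Run Aggregate on fresh samples, with $O(t(m/\gamma)^d)$ in place of $t$.

Let $p_j'$ be given by Lemma 8(b), and put $G=\sum_j(p_j')_+\mathbf 1_{P_j\cap Q_j}$. This is a sum of atoms with disjoint supports. Since $f\ge0$,
$$\|f-G\|_1\le\|f-p\|_1+\sum_j\|p_j'-p_j\|_{1,P_j}.$$
By Cauchy–Schwarz, $\sum_j\sqrt{m^df(P_j)/n}\le\sqrt{tm^d\kappa/n}=O(\epsilon\sqrt\kappa)$. The guarantee now follows from Proposition 7.

For the running time, each sample of the first batch contributes to $O(m^d)$ Fourier coefficients in at most $\Delta$ cells. There are $O(nm^d\Delta)$ rounds. Each round evaluates at most $\Delta$ functions $\widehat q$ and sorts the at most $\Delta\max_P|\mathcal G|$ nonzero atom values. Evaluating the output at a point has the same cost as one round. ∎

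**Remark 10.** In each application below, the list contains suitable cells except with probability $O(\epsilon)$. If it does not, we take $p=0$, for which $\|f-p\|_1=1$. Thus each proof shows $\mathrm{Err}\le2\,\mathrm{OPT}+\Xi'$, with $\Xi'\ge0$ and $\mathbb E\,\Xi'=O(\gamma\,\mathrm{OPT}+\epsilon)$.

This gives the bound in expectation. By convexity and Markov's inequality, it also gives the bound with probability $9/10$ for the hypothesis $T^{-1}\sum_\tau h_\tau$. This average can be evaluated by replaying the updates.

## 6 Listing cells for piecewise polynomials

In this section $Q=\mathbb R^d$ and $\kappa=1$. Fix $g=\sum_ip_i\mathbf 1_{S_i}$ in the class with $\|f-g\|_1\le\min(1,\mathrm{OPT}+\epsilon)$. Then $\|g\|_1\le2$. By Theorem 9, it suffices to find cells that support a function $p$ with
$$\|f-p\|_1\le\|f-g\|_1+O(\epsilon).\tag{5}$$

### 6.1 Simplices: proof of Theorem 1

Let $\beta=c\epsilon/(t(r+1)^{2d})$. Draw $d+1$ batches of $\lceil(t/\epsilon)\ln((d+1)t/\epsilon)\rceil$ samples. For every tuple $(x_0,\dots,x_d)$ with one point from each batch, form the grid
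$$\Big\{x_0+\sum_{j=1}^da_j(x_j-x_0):\ a_j\in\beta\mathbb Z,\ |a_j|\le C\beta^{-d}\Big\}.$$
List every nondegenerate simplex whose vertices lie in one such grid, with $M=2$. The size and load of the list are $\mathrm{poly}(t,r+1,1/\epsilon)$. So Theorem 9 has the required sample size and running time.

To prove (5), let $\nu=\min(f,g_+)$. By Lemma 5, every $A\subseteq S_i$ satisfies
$$\nu(A)\le C(r+1)^{2d}\,\mathrm{vol}(A)/\mathrm{vol}(S_i).\tag{6}$$
Call $S_i$ *heavy* if $\nu(S_i)\ge2\epsilon/t$. Fix a heavy $S_i$, and use coordinates in which it is the standard simplex.

By (6), the points of $S_i$ within distance $\beta$ of any given hyperplane have $\nu$-mass at most $\epsilon/t$. The rest of $S_i$ therefore has $f$-mass at least $\epsilon/t$. So, except with probability $\epsilon/t$, we can successively pick points $x_j\in S_i$ from the batches, each at distance at least $\beta$ from the affine hull of the earlier ones.

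These points span volume at least $\beta^d/d!$. By Cramer's rule, every point of $S_i$ has coordinates $|a_j|=O(\beta^{-d})$, and so it is within $O(\beta)$ of their grid. Shrink $S_i$ about its centroid by a factor $1-C\beta$ and round its vertices to the grid. This gives a listed simplex $S_i'\subseteq S_i$ that misses an $O(\beta)$ fraction of the volume. By (6), $\nu(S_i\setminus S_i')\le\epsilon/t$.

Let $p$ equal $g$ on the simplices $S_i'$ of the heavy pieces, and zero elsewhere. The remaining region has $\nu$-mass at most $2\epsilon$, and $f\le|f-g|+\nu$. This proves (5). ∎

### 6.2 Boxes: proof of Theorem 2

Draw $n_0=O((t/\epsilon)\log(t/\epsilon))$ samples, with $n_0-1$ a power of two. Their coordinates cut each axis into intervals. With probability $1-\epsilon$, all these intervals have marginal mass at most $\epsilon/t$. A *dyadic box* is a product of dyadic ranges of the bounded intervals.

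Let $t'=t(2\log_2n_0)^d$, and draw $O((t'/\epsilon)\log(t'/\epsilon))$ further samples. List each dyadic box $P$ that contains one of them, with $M=4\widehat f(P)$. Each point lies in $O(\log^dn_0)$ dyadic boxes. So the list has size $\widetilde O(t/\epsilon)$ and, using search trees, load $\widetilde O(1)$.

Shrinking each $S_i$ to the grid loses total $f$-mass at most $2d\epsilon$. The shrunken boxes split into at most $t'$ dyadic boxes. Discard those with $f(P)<\epsilon/t'$, which loses mass at most $\epsilon$. Also discard those with $\|g\|_{1,P}>2f(P)$. On such a box $f(P)\le\|f-g\|_{1,P}$, so discarding it does not increase the error.

By the Chernoff bound, with probability $1-\epsilon$ every remaining box has $\widehat f(P)\ge f(P)/2$. It is then listed, and $\|g\|_{1,P}\le M$. The restriction of $g$ to these boxes satisfies (5). Apply Theorem 9 with $t'$ pieces. ∎

## 7 Listing cells for log-concave densities

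We now prove Theorem 3. Assume that $\epsilon$ is small, and let $L=\lceil C\log(1/\epsilon)\rceil$. Write $a\lesssim b$ for $a\le O_\gamma(L^{O(1)})\,b$. If $\mathrm{OPT}\ge1$, the choice $p=0$ in Theorem 9 suffices. Otherwise fix an upper semicontinuous log-concave density $g$ with $\|f-g\|_1\le\min(1,\mathrm{OPT}+\epsilon)$.

### 7.1 Normalization

**Lemma 11.** *From $O(L)$ samples we can compute $O(L)$ affine coordinate systems with the following property. With probability $1-\epsilon$, in one of them $g\ge c$ on the ball $B(0,4\sqrt d)$ and $g(x)\le Ce^{-c|x|}$ everywhere.*

*Proof.* Let $g^*=g(x^*)=\max g$. Integrating $\sqrt{g^*g(x)}\le g((x+x^*)/2)$ gives $\sqrt{g^*}\int\sqrt g\le2^d$. Hence, for every $\beta>0$,
$$\Pr_{X\sim g}[g(X)\le\beta g^*]\le2^d\sqrt\beta.\tag{7}$$

Call a tuple $(x_0,\dots,x_d)$ *useful* if all $g(x_i)\ge\beta g^*$ and its convex hull has volume at least $\beta/g^*$. This notion is affine invariant, so to estimate its probability we may take $g$ isotropic. Then $g^*\ge c$, and all one-dimensional marginals have density at most $1$ [LV07]. Thus each $x_j\sim g$ is within distance $s$ of the affine hull of its predecessors with probability at most $2s$.

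Together with (7), this shows that for a small constant $\beta$, a tuple from $g$ fails to be useful with probability at most $2^{-d-2}$. Since $\int\min(f,g)\ge1/2$, a tuple from $f$ is useful with probability at least $2^{-d-1}-2^{-d-2}$.

Draw $O(L)$ tuples. For each, take the coordinates that send it to a fixed simplex containing $B(0,4\sqrt d)$. For a useful tuple we then have $g^*\ge c$ and $g\ge\beta g^*$ on the simplex, so $g^*\le C$. The convex set $\{g\ge\beta g^*/e\}$ contains the ball and has volume at most $C$. It therefore lies in a ball of radius $C$. Log-concavity along rays gives the exponential decay. ∎

The algorithm builds cells in every coordinate system and pools them. We analyze a system given by Lemma 11.

The convex set $K=\{g\ge e^{-L}g^*\}$ satisfies $B(0,4\sqrt d)\subseteq K\subseteq B(0,R)$ for a known $R=O(L)$. By (7), its complement has $g$-mass at most $\epsilon$. We replace $g$ by $g\mathbf 1_K$, so that now $\|f-g\|_1\le\mathrm{OPT}+2\epsilon$.

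Using a net of directions, cover $B(0,R)$ by $\kappa=O(R^{d-1})$ rotated copies $\mathcal C_1,\dots,\mathcal C_\kappa$ of the cylinder $[-1,1]^{d-1}\times[-R,0]$. Let $Q_j=\mathcal C_j\setminus\bigcup_{i<j}\mathcal C_i$. We treat each cylinder in its own coordinates $x=(z,y)\in\mathbb R^{d-1}\times\mathbb R$.

In these coordinates $K\supseteq[-4,4]^d$. The function
$$q(z)=\min\{y:(z,y)\in K\}$$
is convex on $[-4,4]^{d-1}$ and takes values in $[-R,-4]$. It is therefore $O(R)$-Lipschitz on $[-2,2]^{d-1}$. For $z\in[-4,4]^{d-1}$, the function $g$ vanishes when $y<q(z)$, and $(z,y)\in K$ when $q(z)\le y\le4$.

### 7.2 The algorithm

Let $\sigma$ be a power of two close to $\sqrt\epsilon/L^{C}$, for a large constant $C$. Draw $n_1=\lceil L\sigma^{-(d-1)}/\epsilon\rceil$ fresh samples.

Consider a dyadic cube $Z\subseteq[-1,1]^{d-1}$ of side $\rho\in[\sigma,1]$. Let $z_0$ be its lowest corner plus $(\rho/4,\dots,\rho/4)$, and let $z_i=z_0+(\rho/2)e_i$ for $1\le i<d$. The $i$-th *probe* is the cube of side $\rho/(8d)$ centered at $z_i$.

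**Algorithm FindSlope$(Z,a)$.** Stop if some probe has fewer than $a$ samples over it. Otherwise start from $\theta=0\in\mathbb R^{d-1}$ and repeat the following $O(L)$ times.

1. For $0\le i<d$, let $y_i$ be the $a$-th smallest value of $y-\theta\cdot(z-z_i)$ among the samples over the $i$-th probe.
2. Set $\theta_i=2(y_i-y_0)/\rho$ for $1\le i<d$.

Output $\theta$.

**Lemma 12.** *Let $\ell$ be affine with slope $\theta^*$, where $|\theta^*|_\infty=O(R)$, and let $w\ge\sigma\rho$. Suppose that fewer than $a$ samples over $Z$ have $y<\ell(z)$, and that at least $a$ samples over each probe have $y\le\ell(z)+w$. Then the output satisfies $|\theta-\theta^*|_\infty\le4w/\rho$.*

*Proof.* Let $\delta=|\theta-\theta^*|_\infty$. Over the $i$-th probe,
$$y-\theta\cdot(z-z_i)=(y-\ell(z))+\ell(z_i)+(\theta^*-\theta)\cdot(z-z_i),$$
and the last term has magnitude at most $\rho\delta/16$. So $y_i-\ell(z_i)\in[-\rho\delta/16,\ w+\rho\delta/16]$. The next error is thus at most $2w/\rho+\delta/4$. After $O(\log(R/\sigma))=O(L)$ iterations, it is at most $8w/(3\rho)+\sigma$. ∎

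Let $\Theta(Z)$ consist of $0$ and the outputs of FindSlope$(Z,a)$ for all powers of two $a\le n_1$. A *column* is a dyadic cube $Y$ of side $\sigma$, and $z_Y$ is its center. In cylinder $j$ we list all cells
$$P=\{(z,y):z\in Y,\ y-\theta\cdot(z-z_Y)\in I\},\qquad Q=Q_j,\qquad M=CL\,\mathrm{vol}(P).$$
Here $Y$ is a column, $\theta\in\bigcup_{Z\supseteq Y}\Theta(Z)$, and $I\subseteq[-2R,2R]$ is a dyadic interval with length in $[\sigma^2/2,1]$.

Each column has $O(L^2)$ slopes. So the pooled list has load $\lesssim1$ and size $\lesssim\sigma^{-(d+1)}$. With linear-time selection, it is built in time $\lesssim n_1+\sigma^{-(d+1)}\lesssim\epsilon^{-(d+1)/2}$.

### 7.3 Where the slopes are accurate

The rest of the section is analysis. Choose, in this order,
$$H=C\kappa/\gamma,\qquad\rho_0\approx c/(L^2RH),\qquad\Gamma=CR/\rho_0,\qquad\rho_1\approx80d\,\Gamma\sigma.$$
Here $\rho_0$ is rounded down and $\rho_1$ is rounded up to a power of two. We have $\Gamma\ge4H$ and $\rho_1<\rho_0$. Each of $H$, $1/\rho_0$, $\Gamma$ and $\rho_1/\sigma$ is $\lesssim1$.

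From now on, a *cube* is a dyadic cube $Z$ with side $\rho_Z\in[\rho_1,\rho_0]$. It is a *top* cube if $\rho_Z=\rho_0$. Otherwise $Z^+$ denotes its parent. We use the following notation:

- $Z^*$ is the concentric cube of side $4L\rho_Z$;
- $\omega(Z)$ is the $\ell_1$-diameter of the set of subgradients of $q$ on $Z^*$;
- $\ell_Z$ is a supporting affine function of $q$ at the center of $Z$, and $\theta_Z$ is its slope.

Define the *thickness*
$$w(Z)=\rho_Z^2\max\Big(1,\ \max_{\text{cubes }A\supseteq Z}\frac{2L\,\omega(A)}{\rho_A}\Big).$$

**Lemma 13.**

*(a) $0\le q-\ell_Z\le w(Z)$ on $Z^*$, and $\omega(Z)\le w(Z)/\rho_Z$.*

*(b) $2w(Z)\le w(Z^+)\le4w(Z)$.*

*(c) $LHw(Z)\le1$.*

*(d) For each side $\rho$, we have $\sum_{\rho_Z=\rho}\mathrm{vol}(Z)\,w(Z)\lesssim\rho^2$.*

*Proof.* Part (a) holds because $q-\ell_Z\le2L\rho_Z\,\omega(Z)$ on $Z^*$. Since $Z^*\subseteq(Z^+)^*$, we have $\omega(Z)\le\omega(Z^+)$. So the maximum in the definition of $w(Z)$ is between one and two times that for $Z^+$, which gives (b). For (c), note that top cubes have $w=O(LR\rho_0)$, and use (b).

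For (d), Lemma 6 with $s=3L\rho'$ gives $\sum_{\rho_A=\rho'}\mathrm{vol}(A)\,\omega(A)\le CRL\rho'$ for each side $\rho'$. Bound the maximum by a sum over the $O(L)$ sides. ∎

Call $Z$ *good* if some $\theta\in\Theta(Z)$ satisfies $|\theta-\theta_Z|_\infty\le\Gamma w(Z)/\rho_Z$, and *bad* otherwise. Top cubes are good, because $0\in\Theta(Z)$ and $|\theta_Z|_\infty\le\Gamma\rho_0$. Define the boundary layer
$$\Lambda(Z)=\{(z,y):z\in Z,\ y\le\ell_Z(z)+8w(Z)\}.$$
The next lemma says that FindSlope fails only where this layer is light.

**Lemma 14.** *With probability $1-\epsilon$, every bad cube of every cylinder satisfies*
$$g(\Lambda(Z))\le\frac CH\Big(\|f-g\|_{1,Z\times\mathbb R}+\frac L{n_1}\Big).$$

*Proof.* Write $w=w(Z)$, and call $y-\ell_Z(z)$ the height of $(z,y)$. Take $x\in\Lambda(Z)\cap K$, whose height lies in $[0,8w]$. Take any $x'$ over $Z$ with height in $[9w,Hw]$.

The point $x''=x+L(x'-x)$ lies over $Z^*$ and has height in $[w,LHw]$. By Lemma 13(a) and (c), it belongs to $K$. Log-concavity gives
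$$g(x')\ge g(x)^{1-1/L}g(x'')^{1/L}\ge g(x)/e.$$
Also $g(\Lambda(Z))\le8w\,\mathrm{vol}(Z)\sup_{\Lambda(Z)}g$. So over each probe, the points of height at most $Hw$ have $g$-mass at least $cH\,g(\Lambda(Z))$. The points of negative height over $Z$ have $g$-mass zero. Replacing $g$ by $f$ changes each of these masses by at most $\|f-g\|_{1,Z\times\mathbb R}$.

By the Chernoff bound, with probability $1-\epsilon$ each of these sets $E$, for all cubes and cylinders, contains between $n_1f(E)/2-CL$ and $2n_1f(E)+CL$ samples.

Suppose the inequality in the lemma fails for $Z$, with $C$ large. Then each probe has more than twice as many samples of height at most $Hw$ as $Z$ has samples of negative height. Some power of two $a$ therefore satisfies the hypotheses of Lemma 12, with $Hw$ in place of $w$. Since $4H\le\Gamma$, the cube $Z$ is good. ∎

### 7.4 A good subfamily of cells

**Proposition 15.** *On the event of Lemma 14, each cylinder has $\lesssim\sigma^{-d}$ listed cells with disjoint sets $P$, and affine functions $p_P$ with $\|p_P\|_{1,P}\le M$, such that:*

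*(a) the part of the cylinder not covered by them has $g$-mass at most $(\gamma\|f-g\|_1+2\epsilon)/\kappa$;*

*(b) $\sum_P\|g-p_P\|_{1,P}\le\epsilon/\kappa$.*

*Proof.* **Choosing slopes.** The *stopping cubes* are the maximal cubes that are bad or have side $\rho_1$. They partition $[-1,1]^{d-1}$, and each has a good parent. For a stopping cube $Z$, fix $\theta\in\Theta(Z^+)$ that witnesses the goodness of $Z^+$. We claim that
$$|\theta-\theta_A|_\infty\le4\Gamma w(A)/\rho_A\qquad\text{for every cube }A\supseteq Z.\tag{8}$$
By Lemma 13(b), the ratio $w/\rho$ grows by a factor between one and two from child to parent. For $A\supseteq Z^+$, combine this with $|\theta_{Z^+}-\theta_A|_\infty\le\omega(A)$. For $A=Z$, use $|\theta_{Z^+}-\theta_Z|_\infty\le\omega(Z^+)$. Lemma 13(a) then gives (8).

**Choosing intervals.** Fix a column $Y\subseteq Z$, and write $y'=y-\theta\cdot(z-z_Y)$. For each cube $A\supseteq Z$, let
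$$J_A=\begin{cases}[\,q(z_Y)+5w(A),\ q(z_Y)+20w(A)\,]&A\text{ is not top},\\ [\,q(z_Y)+5w(A),\ 1\,]&A\text{ is top}.\end{cases}$$
By Lemma 13(b), these intervals cover $[q(z_Y)+5w(Z),1]$.

Put $b_A=\sigma w(A)/\rho_A$, which lies in $[\sigma^2,w(A)]$. Cover $J_A$ by the dyadic intervals with length in $(b_A/2,b_A]$ that meet it. This takes $O(\rho_A/\sigma)$ intervals, or $O(R/(\sigma\rho_0))$ if $A$ is top.

Among all intervals obtained for $Y$, keep the maximal ones. Assign each to a cube $A$ that produced it. They define disjoint listed cells, $\lesssim1/\sigma$ per column and $\lesssim\sigma^{-d}$ in total.

**Coverage.** For $z\in Y$ and $A\supseteq Z$,
$$y-\ell_A(z)=\big(y'-q(z_Y)\big)+\big(q(z_Y)-\ell_A(z_Y)\big)+(\theta-\theta_A)\cdot(z-z_Y).\tag{9}$$
The middle term lies in $[0,w(A)]$. By (8), the last term has magnitude at most $2d\Gamma\sigma w(A)/\rho_A\le w(A)$. In particular, $|y-y'|\le w(A)+O(R\sigma)\le1/2$.

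A point of the cylinder has $y\le0$, and so $y'\le1$. If it is uncovered, then $y'<q(z_Y)+5w(Z)$, and (9) places it in $\Lambda(Z)$.

The bad stopping cubes are disjoint, and there are $O(\sigma^{-(d-1)})$ of them. By Lemma 14, their layers have total $g$-mass at most $(C/H)(\|f-g\|_1+\epsilon)$. The other stopping cubes have side $\rho_1$. Since $g\le C$, Lemma 13(d) bounds the mass of their layers by $\lesssim\rho_1^2\lesssim\sigma^2$. The choices of $H$ and $\sigma$ give (a).

**Approximation.** Fix a cube $A$, and write $w=w(A)$. By (9), every cell assigned to $A$ lies in
$$\{z\in A,\ y-\ell_A(z)\ge3w,\ y\le2\}.$$
If $A$ is not top, it also satisfies $y-\ell_A(z)\le23w$. So these cells are covered by $\lesssim1$ *blocks*
$$\{z\in A,\ kw\le y-\ell_A(z)\le(k+1)w\},\qquad k\ge3,$$
each of which meets $\{y\le2\}$.

The concentric threefold dilate of a block lies over $A^*$. On it we have $y\ge\ell_A(z)+2w\ge q(z)$ and $y\le2+O(w+R\rho_0)\le4$. It is therefore contained in $K$.

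Use the affine coordinates $(2z/\rho_A,\ 2(y-\ell_A(z))/w)$, in which each block is a translate of $[-1,1]^d$. The function $\varphi=-\ln(g/g^*)$ is convex and takes values in $[0,L]$ on the threefold dilate. So it is $O(L)$-Lipschitz on the twofold dilate. By (9), each cell assigned to $A$ has $\ell_\infty$-diameter at most
$$s=20d\,\Gamma\sigma/\rho_A\le1/4 .$$

Let $\omega_s$ be as in Lemma 6, for $\varphi$. In each cell $P$, choose a point $x$ at which $\omega_s$ is at most its average over $P$. Choose a subgradient $\zeta$ of $\varphi$ at $x$, and define
$$p_P(x')=g(x)\big(1-\zeta\cdot(x'-x)\big).$$
Then $|p_P|\le CL$ on $P$, which gives $\|p_P\|_{1,P}\le M$. For $x'\in P$, put $u=\varphi(x')-\varphi(x)$, so that $|u|\le CLs$. We have
$$|g(x')-p_P(x')|\le g(x)\,|e^{-u}-1+u|+g(x)\,|u-\zeta\cdot(x'-x)|\le C\big(L^2s^2+s\,\omega_s(x)\big).$$
Here we used $g(x)|e^{-u}-1+u|\le\max(g(x),g(x'))\,u^2/2$.

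The cells are disjoint, so Lemma 6 applied to each block gives
$$\sum_{P\text{ assigned to }A}\|g-p_P\|_{1,P}\lesssim s^2\,\mathrm{vol}(A)\,w(A)\lesssim\frac{\sigma^2}{\rho_A^2}\,\mathrm{vol}(A)\,w(A).$$
By Lemma 13(d), the sum over all $A$ is $\lesssim\sigma^2$. The choice of $\sigma$ gives (b). ∎

*Proof of Theorem 3.* Take the cells of Proposition 15 from all cylinders. Their supports $P\cap Q_j$ are disjoint, and each point lies in at most $\kappa$ of the sets $P$. For $p=\sum p_P\mathbf 1_{P\cap Q_j}$, the proposition gives
$$\|f-p\|_1\le(1+\gamma)\|f-g\|_1+3\epsilon,\qquad\sum_P\|f-p_P\|_{1,P}\le\kappa\|f-g\|_1+\epsilon.$$
Apply Theorem 9 with $r=1$, $t\lesssim\sigma^{-d}$, and the parameters $\gamma/\kappa$ and $\epsilon/\sqrt\kappa$. The expected error is $(2+O(\gamma))\mathrm{OPT}+O(\epsilon)$. The load is $\lesssim1$, so both the sample size and the running time are $\lesssim\sigma^{-d}\epsilon^{-2}\lesssim\epsilon^{-(d+4)/2}$. ∎

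## 8 Applications

As in one dimension, an approximation theorem for a family immediately gives an agnostic learner.

**Corollary 16.** *Mixtures of $k$ spherical Gaussians with arbitrary means and variances can be learned with factor $2+\gamma$ in $\widetilde O(k/\epsilon^2)$ samples and time. For arbitrary covariances, $\widetilde O(k^d/\epsilon^2)$ samples and $\mathrm{poly}(k,1/\epsilon)$ time suffice.*

*Proof.* By Taylor expansion, the standard Gaussian is $\epsilon$-close to a polynomial of degree $O(\log(1/\epsilon))$ restricted to any union of cubes that contains $B(0,C\sqrt{\log(1/\epsilon)})$ and has diameter $O(\sqrt{\log(1/\epsilon)})$.

For a spherical component, we can use $2^d$ dyadic cubes. The compressed quadtree of all these cubes has $O(k)$ regions, each a cube or a difference of two nested cubes. Each region splits into at most $2d$ boxes, so Theorem 2 applies.

For general covariances, use one parallelepiped per component. The bounded cells of the arrangement of their $2dk$ facet hyperplanes can be triangulated with $O(k^d)$ simplices [Mat02]. So Theorem 1 applies. ∎

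We do not know whether $k^d$ can be replaced by $k$ in polynomial time, or whether Theorem 3 extends to mixtures.

## 9 A lower bound for slanted pieces

*Proof of Theorem 4.* Let
$$\psi=2^{-d}\sum_{j=0}^d(-1)^j\binom dj\mathbf 1_{[j,j+1)}.$$
Then $|\psi|\le1$, $\int\psi=0$, and $\|\psi\|_1=1$. Its Fourier transform satisfies $|\widehat\psi(s)|\le\min(1,|s|)^d$, and hence $|\widehat\psi(s)|^2\le|s|^{d-1}$.

Let $f_0$ be uniform on $[0,1]^d$, and let $\delta=3\epsilon$. For $a\in[0,1/(4d)]^{d-1}$ and $b\in[0,1/4]$, define on the cube
$$f_{a,b}(z,y)=1+\psi\big((y-a\cdot z-b)/\delta\big).$$
For small $\epsilon$, this is a density with $\|f_{a,b}-f_0\|_1=\delta$. It is constant on each of $d+3$ polytopes with $2d$ facets, so it belongs to $\mathcal P_{t,0}$ for some $t=t(d)$.

Fix a query $u$, set to zero outside the cube. For all $(a,b)\in\mathbb R^d$, let
$$D(a,b)=\int u(z,y)\,\psi\big((y-a\cdot z-b)/\delta\big)\,dz\,dy .$$
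The Fourier transform of $D$ in $b$ is $\delta\,\widehat\psi(-\delta s)\,\widehat u(-sa,s)$. Plancherel's theorem and the substitution $\zeta=-sa$ give
$$\int D^2\,da\,db\le C\delta^2\int\frac{|\widehat\psi(\delta s)|^2}{|s|^{d-1}}\,|\widehat u(\zeta,s)|^2\,d\zeta\,ds\le C\delta^{d+1}.$$
So for uniformly random parameters in the ranges above, $\Pr[|D(a,b)|>\tau]\le C\delta^{d+1}/\tau^2$.

Run the algorithm with exact answers for $f_0$. Except with probability $Cq\delta^{d+1}/\tau^2$, all these answers are also valid for $f_{a,b}$. An oracle for $f_{a,b}$ may give them for as long as they are valid. No hypothesis is $\epsilon$-close to both densities. Hence $1/10+1/10+Cq\delta^{d+1}/\tau^2\ge1$, which proves the theorem. ∎
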